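# Uniform large deviations and the Kolmogorov–Johnson–Mehl–Avrami law for stochastic reaction-diffusion equations

Claude

*Autonomous unpublished manuscript*

**Abstract:** We study a bistable reaction-diffusion equation on $\mathbb R^d$, $d\ge1$, perturbed by a small translation invariant noise and started in its metastable phase. We first combine a uniform large deviation estimate with controls of vanishing cost to show that critical droplets do not linger, and to find the exponential order of the nucleation rate. We then prove that the rescaled solution converges to the Johnson–Mehl growth model, in which droplets appear as a Poisson process and expand at the speed of the travelling wave. This derives the Kolmogorov–Johnson–Mehl–Avrami formula from the equation itself, and proves in every dimension a picture proposed on the line by Vanden-Eijnden and Westdickenberg. No Gibbs measure is used. As applications, we identify the zero-noise limit of the invariant measures and compute the relaxation exponent for space-time white noise.

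**Keywords:** Uniform large deviations; metastability; nucleation and growth; Avrami formula; stochastic Allen–Cahn equation

**AMS Subject Classification:** 60H15; 60F10; 35K57; 82C26.

## 1 Introduction

Let $f$ be a bistable nonlinearity with stable zeros $0$ and $1$. Consider the equation

$$\partial_tu=\Delta u+f(u),\qquad t>0,\ x\in\mathbb R^d,\tag{1.1}$$

together with its noisy version

$$\partial_tu^\varepsilon=\Delta u^\varepsilon+f(u^\varepsilon)+\sqrt\varepsilon\,\rho*\xi,\qquad u^\varepsilon(0,\cdot)=0.\tag{1.2}$$

Here $\xi$ is space-time white noise on $\mathbb R^{1+d}$ and $*$ is convolution in space. We work under two conditions.

$(\mathbf A_1)$ The function $f\in C^2(\mathbb R)$ has exactly three zeros $0<\theta<1$. Moreover $f'(\theta)>0$, $f'<0$ on $(-\infty,0]\cup[1,\infty)$, and $\int_0^1f>0$. For some $c_0>0$ and $\nu>1$, $f'(s)\le-c_0|s|^{\nu-1}$ when $|s|$ is large.

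$(\mathbf A_2)$ Either $\rho$ is a smooth probability density supported in the unit ball, or $d=1$ and $\rho$ is the Dirac mass.

Under $(\mathbf A_1)$ there is a travelling wave $U$ with $U''+cU'+f(U)=0$, $U'<0$, $U(-\infty)=1$ and $U(+\infty)=0$. Its speed $c$ is positive [1, 13], so the phase $0$ is metastable. On the whole space the noise creates large droplets of the phase $1$ immediately, somewhere. There is therefore no exit time, and the question is how the state seen in a bounded window passes from $0$ to $1$.

The classical answer is due to Kolmogorov [18], Johnson and Mehl [17] and Avrami [2]. If droplets are born as a Poisson process of intensity $\kappa$ and grow as balls at speed $c$, then the transformed fraction at time $t$ is

$$1-\exp\Big(-\frac{|B_1|\,c^d}{d+1}\,\kappa\,t^{d+1}\Big).\tag{1.3}$$

This KJMA formula is the standard description of the kinetics of a first order phase change. Its two hypotheses are postulates. The problem is to derive them from a dynamics in which neither is built in.

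Let us review what is known. On a bounded interval, the transition for (1.2) is a single event with an asymptotically exponential waiting time [12, 21]. Its mean is known sharply for gradient systems [3, 5, 8]. Vanden-Eijnden and Westdickenberg [26] considered very long intervals. They proposed splitting the system into nearly independent pieces, and arrived at the Johnson–Mehl model by a formal argument.

For kinetic Ising models in infinite volume, Dehghanpour and Schonmann [10], Schonmann and Shlosman [25] and Cerf and Manzo [9] determined the relaxation time on the logarithmic scale. Bovier, den Hollander and Spitoni [7] obtained sharp asymptotics for the first critical droplet in a large volume. These results do not give the profile (1.3). To our knowledge, that profile has not been proved for (1.2) in any dimension.

Our starting point is the method of Jiang, Wang, Zhai and Zhang [16] for finite-dimensional systems with unbounded coefficients and degenerate noise. They use a uniform form of the large deviation principle of [14], together with explicit controls that leave an equilibrium at arbitrarily small cost. This shows that repellers and acyclic saddle chains carry no limiting mass, and only an upper bound on the quasipotential near the equilibrium is needed. We apply this idea to critical droplets, which are the saddles of (1.1). They form a non-compact family and may occur in any number, so the cheap control must work for all bounded configurations at once.

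Our contributions are the following.

- *A uniform way of leaving saddles.* If a bounded configuration survives a period of length $r$ with small noise, then an additional force of size $e^{-r/C}$ makes it supercritical (Proposition 2.1). No classification of stationary solutions is needed.

- *The nucleation rate.* It has exponential order $e^{-V/\varepsilon}$, where $V$ is a quasipotential. Forces of the above size change it only by a factor $1+o(1)$ (Theorem 2.1).

- *The KJMA law.* On the scale $\ell_\varepsilon=\exp\big(\frac{V+o(1)}{(d+1)\varepsilon}\big)$, the field $u^\varepsilon$ converges to the Johnson–Mehl model (Theorem 3.1). In particular (1.3) holds.

Section 2 contains the large deviation estimates and the analysis of one nucleation event. Section 3 proves the scaling limit. Section 4 gives applications.

## 2 Uniform large deviations for nucleation

We write $p=(t,x)$, denote closed balls of $\mathbb R^d$ by $B_r(x)$, and put

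$$Q_r(p)=[t-r,t+r]\times B_r(x),\qquad Q_r^-(p)=[t-r,t]\times B_r(x).$$

The letter $C$ denotes constants independent of $\varepsilon$. We use interior estimates, maximum principles and the Harnack inequality for linear parabolic equations as in [20]. Fix $\beta,\lambda>0$ such that

$$f'\le-\lambda\quad\text{on }(-\infty,4\beta]\cup[1-4\beta,\infty).$$

Then $4\beta<\theta<1-4\beta$.

### 2.1 The main result on nucleation

We first give (1.2) a pathwise form, using a truncated heat kernel as in [15]. Let $k$ be the heat kernel times a smooth cut-off which equals $1$ near the origin and is supported in the unit ball of $\mathbb R^{1+d}$. Then $(\partial_t-\Delta)k$ is the Dirac mass minus a smooth function $k_1$. Write $\star$ for space-time convolution. For $h\in L^2(\mathbb R^{1+d})$ put

$$\omega_h=(z_h,g_h)=\big(k\star(\rho*h),\ k_1\star(\rho*h)\big),\qquad \omega^\varepsilon=\sqrt\varepsilon\,\omega_\xi .$$

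By $(\mathbf A_2)$ the kernels are square integrable, and $\omega^\varepsilon$ is a continuous stationary Gaussian field. The value $\omega_h(p)$ depends only on $h$ within distance $2$ of $p$ and at earlier times. Moreover

$$|\omega_h(p)|\le C_0\|h\|_{L^2(\{|q-p|\le2\})},\qquad(\partial_t-\Delta)z_h+g_h=\rho*h.\tag{2.1}$$

If $h_n\to h$ weakly, then $\omega_{h_n}\to\omega_h$ locally uniformly.

**Definition 2.1.** Let $\omega=(z,g)$ be continuous and $\alpha\in\mathbb R$. A continuous function $u$ is an *$(\omega,\alpha)$-solution* if, in the sense of distributions,

$$(\partial_t-\Delta)(u-z)=f(u)+g+\alpha .$$

We say that $u$ has a *droplet of radius $r$* at $(t,x)$ if $u(t,\cdot)\ge1-\beta$ on $B_r(x)$.

The function $u-z$ is a strong solution of a parabolic equation. Hence solutions with the same $\omega$ obey the comparison principle, and the Dirichlet problem on a cylinder is well posed for continuous data. A solution of (1.2) is a random $(\omega^\varepsilon,0)$-solution on $[0,\infty)\times\mathbb R^d$. Existence follows from local bounds such as Lemma 2.2 below, and our results hold for every solution.

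Let $u^h$ be the bounded solution of the skeleton equation

$$\partial_tu^h=\Delta u^h+f(u^h)+\rho*h,\qquad u^h(0,\cdot)=0 .$$

It is an $(\omega_h,0)$-solution. With $\|\cdot\|$ the $L^2$ norm, define

$$V=\inf\Big\{\tfrac12\|h\|^2:\ u^h(t,\cdot)\to1\text{ locally uniformly as }t\to\infty\Big\}.\tag{2.2}$$

Next we define local nucleation events. Put

$$L=\lceil1/\varepsilon\rceil,\qquad a=e^{-\sqrt L}.$$

For $j=(t_j,x_j)\in\mathbb Z^{1+d}$, let $D_j=[t_j-L^3,t_j+L^3]\times B_{L^4}(x_j)$. Let $w_j^\alpha$ be the $(\omega^\varepsilon,\alpha)$-solution on $D_j$ which equals $-A_*$ on the parabolic boundary. The constant $A_*$ is fixed at the end of Subsection 2.2. Set

$$E_j^\alpha=\{w_j^\alpha\text{ has a droplet of radius }L\text{ contained in }D_j\}.$$

This event increases with $\alpha$, and depends only on $\xi$ within distance $2$ of $D_j$.

**Theorem 2.1.** *Assume $(\mathbf A_1)$ and $(\mathbf A_2)$. Then $0<V<\infty$. If $J_\varepsilon\subset\mathbb Z^{1+d}$ are nonempty sets of diameter at most a fixed power of $L$, then*

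$$\text{(i)}\ \ \lim_{\varepsilon\to0}\varepsilon\log\mathbb P\Big(\bigcup_{j\in J_\varepsilon}E_j^0\Big)=-V,\qquad\text{(ii)}\ \ \lim_{\varepsilon\to0}\frac{\mathbb P\big(\bigcup_{j\in J_\varepsilon}E_j^{2a}\big)}{\mathbb P\big(\bigcup_{j\in J_\varepsilon}E_j^{0}\big)}=1.$$

The proof is given in Subsection 2.4.

### 2.2 Auxiliary estimates

Call a compact set $D$ *$M$-regular* if $\sup_D|\omega^\varepsilon-\omega_h|\le\varepsilon^{1/4}$ for some $h$ with $\frac12\|h\|^2\le M$. The first lemma is a large deviation principle that is uniform over growing sets. It follows the isoperimetric approach of [19].

**Lemma 2.1.** *Fix $m$, and let $D$ range over compact sets of diameter at most $L^m$. Then $\mathbb P(\sup_D|\omega^\varepsilon|\le\varepsilon^{1/4})\to1$ uniformly in $D$. For small $\varepsilon$, all $M>0$ and all $h$,*

$$\mathbb P(D\text{ is not }M\text{-regular})\le e^{-M/\varepsilon},\qquad\mathbb P\Big(\sup_D|\omega^\varepsilon-\omega_h|\le\varepsilon^{1/4}\Big)\ge\tfrac12e^{-\|h\|^2/(2\varepsilon)}.$$

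*Furthermore, suppose $\frac12\|h\|^2\le M$ and $|\omega-\omega_h|\le\delta/2$ on some set. Then the points of that set where $|\omega|>\delta$ are covered by $N(M,\delta)$ Euclidean balls of radius $4$.*

**Proof.** On a unit cube, Fernique's theorem gives $\mathbb P(\sup|\omega^\varepsilon|>\varepsilon^{1/4})\le Ce^{-\varepsilon^{-1/2}/C}$. A union bound gives the first claim.

Borell's inequality [6] says the following. If a set has probability at least $\frac12$ under a centered Gaussian measure, then its sum with the Cameron–Martin ball of radius $r$ has probability at least $1-e^{-r^2/2}$. Taking $r=\sqrt{2M/\varepsilon}$ gives the upper bound. The lower bound follows from the Cameron–Martin formula and Jensen's inequality, since the set $\{\sup_D|\omega|\le\varepsilon^{1/4}\}$ is symmetric.

Finally, by (2.1), each point with $|\omega|>\delta$ carries $L^2$ norm at least $\delta/(2C_0)$ of $h$ within distance $2$. A maximal $4$-separated family of such points is therefore of bounded size. ∎

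The superlinear dissipation in $(\mathbf A_1)$ takes the place of a Lyapunov condition. Bounds of the next type are known; see [22].

**Lemma 2.2.** *For each $A_0$ there are $A\ge A_*\ge A_0+1$ such that every $(\omega,\alpha)$-solution with $|\omega|\le A_0$ and $|\alpha|\le1$ has the following properties.*

*(i) We have $|u(t,x)|\le A_*$ if $u$ is defined on $Q_1^-(t,x)$, or if $u$ is defined on $[0,t]\times B_1(x)$ and $|u(0,\cdot)|\le1$.*

*(ii) We have $|u|\le A$ on a cylinder if $|u|\le A_*$ on its parabolic boundary.*

**Proof.** The function $v=u-z$ satisfies $(\partial_t-\Delta)v\le-C^{-1}v^\nu$ where $v\ge C$, and so does $-v$. For large $K$, each of the functions $K$, $Ks^{-1/(\nu-1)}$ and $K(1-|y|^2)^{-2/(\nu-1)}$ is a supersolution of this inequality on $\{s>0,|y|<1\}$. So are their sums. Comparison gives both claims. ∎

**Lemma 2.3.** *Let $A\ge1$, and let $\Lambda\ge2$ bound $|f'|$ on $[-3A,3A]$. For $i=1,2$, let $u_i$ be an $(\omega_i,\alpha_i)$-solution on $[0,\tau]\times B_r$ with $|u_i|,|\omega_i|\le A$ and $|\alpha_i|\le1$. There is $C=C(A)$ such that the following hold with $\mathcal E=Ce^{Ct+|x|-r}$.*

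*(a) $u_1-u_2\le Ce^{Ct}\big(\sup(u_1-u_2)^+(0,\cdot)+\sup|\omega_1-\omega_2|+|\alpha_1-\alpha_2|\big)+\mathcal E$.*

*(b) If $\omega_1=\omega_2$, $\alpha_1\le\alpha_2$ and $u_1\le4\beta$, then $u_1-u_2\le2Ae^{-\lambda t}+\mathcal E$.*

*(c) Let $\omega_1=\omega_2$ and $\alpha_2-\alpha_1=b>0$. If $u_1-u_2\le\frac b{2\Lambda}$ at time $0$, then $u_1-u_2\le-\frac b{2\Lambda}+\mathcal E$ for $t\ge1$. This holds for all $t\ge0$ if $u_1-u_2\le-\frac b{2\Lambda}$ at time $0$.*

*(d) Let $|\omega_1|,|\alpha_1|\le\delta$ with $\delta$ small. Let $m_\pm'=f(m_\pm)\pm(\Lambda+2)\delta$, with $|m_\pm(0)|\le2A$ and $m_-(0)+\delta\le u_1(0,\cdot)\le m_+(0)-\delta$. Then $m_--\delta-\mathcal E\le u_1\le m_++\delta+\mathcal E$.*

**Proof.** Suppose $\psi\le C'$, $\psi(0,\cdot)\le0$, and $(\partial_t-\Delta)\psi\le\Lambda\psi$ on $\{\psi>0\}$. The maximum principle gives

$$\psi\le C'\exp\Big((\Lambda+d+1)t+\sqrt{1+|x|^2}-r\Big).\tag{2.3}$$

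For (a), apply this to $(u_1-z_1)-(u_2-z_2)$ minus a suitable exponential function of $t$. For (b), use $u_1-u_2-2Ae^{-\lambda t}$. For (d), use $u_1-z_1-m_+$ and $m_--(u_1-z_1)$.

For (c), use $u_1-u_2-m$, where $m'=\Lambda|m|-b$ and $m(0)=\pm b/(2\Lambda)$. Since $m'\le-b/2$ while $|m|\le b/(2\Lambda)$, we have $m\le-b/(2\Lambda)$ from time $2/\Lambda\le1$ on. ∎

For bounded solutions on the whole space, we may let $r\to\infty$ and take $\mathcal E=0$.

**Lemma 2.4.** *Let $A\ge1$ and $0<\eta\le c/8$. There are $T,R\ge1$ and $\delta>0$ with the following property. Let $\tau\ge T$ and $R'\ge R$. Let $u$ be an $(\omega,\alpha)$-solution on $[0,\tau]\times B_{R'+R+(c+\eta)\tau}$ with $|u|\le A$ and $|\omega|,|\alpha|\le\delta$.*

*(i) If $u(0,\cdot)\ge1-\beta$ on $B_{R'}$, then $u(\tau,\cdot)\ge1-\beta$ on $B_{R'+(c-\eta)\tau}$.*

*(ii) If $u(0,\cdot)\le2\beta$ on $B_{R'+(c+\eta)\tau}$, then $u(\tau,\cdot)\le2\beta$ on $B_{R'}$.*

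**Proof.** Let $W_\pm(t,s)$ solve (1.1) on the line, with continuous nonincreasing initial data. The datum of $W_-$ equals $1-\beta$ for $s\le-2$ and $-A$ for $s\ge-1$. The datum of $W_+$ equals $A$ for $s\le1$ and $2\beta$ for $s\ge2$.

After a finite time, the limits of $W_\pm$ at $-\infty$ and $+\infty$ are within $\beta/2$ of $1$ and $0$. From then on $W_\pm$ lie between translates of the Fife–McLeod sub- and supersolutions [13],

$$U\big(s-ct\pm\sigma(1-e^{-\lambda t})\big)\mp\beta e^{-\lambda t},\qquad\sigma\text{ large}.$$

Hence there is $T$ such that, for $\tau\ge T$,

$$W_-(\tau,s)\ge1-\tfrac\beta2\ \text{ for }s\le(c-\eta)\tau,\qquad W_+(\tau,s)\le\beta\ \text{ for }s\ge(c+\eta)\tau.$$

By iteration it suffices to treat $\tau\in[T,2T]$. Choose $r\ge2$ large and $\delta$ small, so that the errors in Lemma 2.3(a) at the center of $B_r$ are below $\beta/2$ up to time $2T$. Put $R=r^2$.

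Let $x=|x|e$, with $|e|=1$, be a point of the ball in the conclusion. If $y\in B_r(x)$, $R_1\ge R$ and $y\cdot e\le R_1-1$, then $|y|\le R_1$. So on $B_r(x)$ we have $u(0,y)\ge W_-(0,y\cdot e-R')$ in case (i), and $u(0,y)\le W_+(0,R'+(c+\eta)\tau-y\cdot e)$ in case (ii). Lemma 2.3(a) gives the claims. ∎

We can now check that $0<V<\infty$. If $\|h\|$ is small, then (2.1) and Lemma 2.3(d) give $u^h\le\beta$. Thus $V>0$.

Next take $h=K\mathbf 1_{[0,1]\times B_{r+1}}$ with $K=1+\max_{[0,1]}|f|$. Then $u^h$ is bounded independently of $r$. For large $r$, (2.3) and comparison with $m'=f(m)+K$ show that it has a droplet of radius $r/2$ at time $1$. By Lemmas 2.4(i) and 2.3(d), $u^h\to1$ locally uniformly. Thus $V<\infty$.

**Choice of constants.** From now on $M=V+1$ and $A_0=C_0\sqrt{2M}+1$, so that $|\omega^\varepsilon|\le A_0$ on $M$-regular sets. The constants $A_*$ and $A$ are those of Lemma 2.2. We write $R_0,\delta_0$ for the constants $R,\delta$ of Lemma 2.4 with $\eta=c/8$. Switching the control off once a droplet has formed, we obtain

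$$u^h\text{ has a droplet of radius }R_0\quad\Longrightarrow\quad\tfrac12\|h\|^2\ge V.\tag{2.4}$$

### 2.3 Leaving a critical configuration

The next lemma says that any configuration which is neither close to $0$ nor a droplet amplifies positive perturbations. The proof is a linearized form of the sliding method [4].

**Lemma 2.5.** *There are $T_0\ge R_0$ and $\delta_1\in(0,\delta_0]$ with the following property. On $Q^-_{T_0}(p)$, let $u$ be an $(\omega,\alpha)$-solution with $|u|\le A$ and $|\omega|,|\alpha|\le\delta_1$. Let $\zeta\ge0$ solve*

$$\partial_t\zeta=\Delta\zeta+f'(u)\zeta+\gamma\tag{2.5}$$

*with a constant $\gamma\ge0$, and suppose $\zeta\ge1$ on $\{u\ge\beta\}$. If $u(p)\ge\beta$ and $u$ has no droplet of radius $R_0$ at $p$, then $\zeta(p)\ge2$.*

**Proof.** We use the following fact. If $\phi\ge0$ solves an equation of the form (2.5) on $Q_r^-(0)$, then

$$\gamma\le C\phi(0),\qquad\sup_K\phi\le C_K\phi(0)\tag{2.6}$$

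for each compact $K\subset\{t<0\}$ and all large $r$. The first bound follows by comparison on the unit cylinder. The second is the Harnack inequality for $\phi+\gamma$, which solves a homogeneous equation with bounded coefficients.

*Step 1: a limit problem.* Suppose the lemma fails for $T_0=n$ and $\delta_1=1/n$, with $p=0$, for all large $n$. By (2.6) and interior estimates, we obtain along a subsequence:

- a bounded solution $w$ of (1.1) on $\{t\le0\}$, with $w(0,0)\ge\beta$ and $w\not\equiv1$;
- a solution $\zeta\ge0$ of (2.5) on $\{t<0\}$, with $u=w$, such that $\zeta\ge1$ on $\{w>\beta\}$.

*Step 2: $w$ does not depend on $x$.* Fix a unit vector $e$. The derivative $\partial_ew$ is bounded and solves (2.5) with $\gamma=0$. Let $\varrho\in[0,\infty)$ be the least number such that $\partial_ew\le\varrho\zeta$ on $\{t\le-1,\ w>\beta\}$.

The function $(\partial_ew-\varrho\zeta)^+$ is bounded on $\{t\le-1\}$, and it is positive only where $f'(w)\le-\lambda$. It is thus a bounded ancient subsolution of $\partial_t-\Delta+\lambda$, so it vanishes. Hence $\phi=\varrho\zeta-\partial_ew\ge0$ on $\{t\le-1\}$.

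Suppose $\varrho>0$. Choose $p_n\in\{t\le-1,\ w>\beta\}$ with $(\partial_ew/\zeta)(p_n)\to\varrho$. Then $\zeta(p_n)$ is bounded and $\phi(p_n)\to0$. By (2.6), $\phi(p_n+\cdot)\to0$ locally uniformly on $\{t<0\}$. Let $w_\infty$ be a $C^1_{\rm loc}$ limit point of $w(p_n+\cdot)$. Then

$$w_\infty(0,0)\ge\beta,\qquad\partial_ew_\infty(0,0)\ge\varrho,\qquad\partial_ew_\infty\ge\varrho\ \text{ on }\{t\le0,\ w_\infty>\beta\},$$

where the last inequality extends to $t=0$ by continuity. It follows that $w_\infty(0,se)\ge\beta+\varrho s$ for all $s>0$, which contradicts boundedness. So $\varrho=0$ for every $e$, and $w=w(t)$.

*Step 3: conclusion.* A bounded ancient solution of $w'=f(w)$ with $w(0)>0$ and $w\not\equiv1$ tends to $\theta$ as $t\to-\infty$. Therefore $\zeta(-s,\cdot)\ge1$ for large $s$, and

$$\zeta(-1,0)\ge\exp\int_{-s}^{-1}f'(w(t))\,dt\longrightarrow\infty\qquad(s\to\infty).$$

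This is a contradiction. ∎

We decrease $\delta_1$, if necessary, so that Lemma 2.3(d) gives

$$u\le\tfrac\beta2+\mathcal E\quad\text{whenever }u(0,\cdot)=0\text{ and }|\omega|,|\alpha|\le\delta_1.\tag{2.7}$$

**Proposition 2.1.** *There is $C_1$ such that the following holds. Let $r\ge C_1$, $b\ge C_1e^{-r/C_1}$ and $[\alpha_0,\alpha_0+b]\subset[-\delta_1,\delta_1]$. For $\alpha$ in this interval, let $w^\alpha$ be the $(\omega,\alpha)$-solutions on a cylinder containing $Q_r^-(p)$, with common boundary values. Suppose $|w^\alpha|\le A$ and $|\omega|\le\delta_1$ on $Q_r^-(p)$. If $w^{\alpha_0}(p)\ge\beta$, then $w^{\alpha_0+b}$ has a droplet of radius $R_0$ at some point of $Q^-_{r/2}(p)$.*

**Proof.** Suppose not. By comparison, no $w^\alpha$ has such a droplet, and $w^\alpha(p)\ge\beta$ for every $\alpha$. Fix $\alpha$. The derivative $\zeta=\partial_\alpha w^\alpha\ge0$ solves (2.5) with $\gamma=1$. By the first bound in (2.6), $\zeta\ge1/C$ on $Q^-_{r/2}(p)$.

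Put $p_0=p$ and $n=\lfloor r/(2T_0)\rfloor$. For $i<n$, let $p_{i+1}$ minimize $\zeta$ over $Q^-_{T_0}(p_i)\cap\{w^\alpha\ge\beta\}$. All these points lie in $Q^-_{r/2}(p)$. Lemma 2.5, applied to $\zeta/\zeta(p_{i+1})$, gives $\zeta(p_i)\ge2\zeta(p_{i+1})$. Hence $\partial_\alpha w^\alpha(p)\ge2^n/C$.

Integrating in $\alpha$ gives $2A\ge b\,2^n/C$, which is false if $C_1$ is large. ∎

**Remark 2.1.** For (1.1) with compactly supported data, sharp thresholds between extinction and propagation were proved in [27, 11, 24]. Proposition 2.1 is a local and quantitative statement of this kind. It allows arbitrary bounded data and a rough perturbation of fixed small size.

### 2.4 Proof of Theorem 2.1

We first show that a control of cost below $V$ cannot create anything lasting, even when helped by a small error acting for all time.

**Lemma 2.6.** *Let $V'<V$. There are $L_0$ and $\delta_2\in(0,1)$ with the following property. Suppose $\frac12\|h\|^2\le V'$, $\sup_{\mathbb R^{1+d}}|\omega-\omega_h|\le\delta_2$ and $|\alpha|\le\delta_2$. Let $\bar u$ be the bounded $(\omega,\alpha)$-solution on $\{t\ge0\}$ with $\bar u(0,\cdot)=\delta_2$. Then $\bar u(p)\le2\beta$ at every $p$ such that $|\omega|\le\delta_1$ on $Q_{L_0^2}(p)$.*

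**Proof.** Put $b=C_1e^{-L_0/C_1}$. With $C$ as in Lemma 2.3, choose $L_0\ge C_1$ so large that

$$b\le\delta_1,\qquad Ce^{CL_0-L_0^2}<\tfrac\beta2,\qquad b\big(L_0|B_{L_0+1}|\big)^{1/2}<\sqrt{2V}-\sqrt{2V'}.\tag{2.8}$$

Suppose the claim fails for $\delta_2=1/n$, for all $n\ge2$, with solutions $\bar u_n$ and controls $h_n$. Choose a violating point $p_n=(t_n,x_n)$ such that no violating point has time smaller than $t_n-1$.

*Step 1.* We find $h$ and $p$ such that

$$\tfrac12\|h\|^2\le V',\qquad u^h(p)\ge\beta,\qquad|\omega_h|\le\delta_1\ \text{ on }Q_{L_0^2}(p).\tag{2.9}$$

If $t_n$ is bounded, translate by $(0,x_n)$ and take a weak limit point $h$ of the controls. Lemma 2.3(a) gives (2.9).

Otherwise we may assume $t_n\to\infty$, and we translate by $p_n$. Along a subsequence, the controls converge weakly to some $h$, and the solutions converge locally uniformly to a bounded $(\omega_h,0)$-solution $w$ on $\mathbb R^{1+d}$. We have $w(0,0)\ge2\beta$ and $|\omega_h|\le\delta_1$ on $Q_{L_0^2}(0)$.

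By (2.1), there is $S\ge2$ such that $|\omega_h|\le\delta_1/2$ on $Q_{L_0^2}(q)$ for every $q$ with time at most $-S$. The choice of $p_n$ then gives $w\le2\beta$ on $\{t\le-S\}$. Let $w_m$ be the bounded $(\omega_h,0)$-solution started from $0$ at time $-m$. Lemma 2.3(b) on $[-m,-S]$ and Lemma 2.3(a) on $[-S,0]$ give $w_m(0,0)\ge\beta$ for large $m$. A shift of time yields (2.9).

*Step 2.* By (2.7) and (2.8), the point $p=(t,x)$ has $t>L_0$. Apply Proposition 2.1 on $Q^-_{L_0}(p)$, with boundary values $u^h$ and $\alpha_0=0$. It shows that $w^b$ has a droplet of radius $R_0$. Put

$$h'=h+b\,\mathbf 1_{[t-L_0,t]\times B_{L_0+1}(x)}.$$

Since $\rho\ge0$, comparison gives first $u^{h'}\ge u^h$, and then $u^{h'}\ge w^b$ on $Q^-_{L_0}(p)$. By (2.4), $\frac12\|h'\|^2\ge V$. This contradicts (2.8). ∎

**Proof of (i).** The set $J_\varepsilon$ has polynomially many points, so it suffices to treat $E_0^0$.

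Let $V'<V$ and suppose $D_0$ is $V'$-regular. Extend $\omega^\varepsilon|_{D_0}$ to a continuous $\omega$ on $\mathbb R^{1+d}$ with $|\omega-\omega_h|\le\varepsilon^{1/4}$. Let $\bar u$ be as in Lemma 2.6, with $\alpha=0$ and initial time $-L^3$. Since $\bar u\ge-A_*$, we have $w_0^0\le\bar u$. The set $\{|\omega|>\delta_1\}$ is covered by boundedly many balls of radius $4$. So for small $\varepsilon$, any droplet of radius $L$ contains a point to which Lemma 2.6 applies. As $1-\beta>2\beta$, the event $E_0^0$ does not occur. Lemma 2.1 gives $\mathbb P(E_0^0)\le e^{-V'/\varepsilon}$.

Conversely, let $\gamma\in(0,1)$. Choose $h$ with $\frac12\|h\|^2\le V+\gamma$ and $u^h\to1$. By Lemma 2.3(a) and Lemma 2.4(i), we may assume that $h$ has compact support in $\{t\ge0\}$. Fix a time $s$ such that $\omega_h=0$ after $s$ and $u^h(s,\cdot)\ge1-\beta/2$ on $B_{R_0}$.

Suppose $|\omega^\varepsilon-\omega_h|\le\varepsilon^{1/4}$ on $D_0$. Lemma 2.3(d) on $[-\sqrt L,0]\times B_{L^2}$ gives $w_0^0(0,\cdot)\ge-o(1)$ on $B_L$. By Lemma 2.3(a), $w_0^0$ has a droplet of radius $R_0$ at $(s,0)$. By Lemma 2.4(i), it reaches radius $L$ within time $CL$. Hence $\mathbb P(E_0^0)\ge\frac12e^{-(V+\gamma)/\varepsilon}$.

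**Proof of (ii).** We absorb the force in a Cameron–Martin shift, a device also used in Gaussian percolation [23]. Let $G^\alpha=\bigcup_{j\in J_\varepsilon}E_j^\alpha$. Let $h$ equal $2a$ within distance $2$ of $\bigcup_{j\in J_\varepsilon}D_j$, and $0$ elsewhere. By (2.1), $\xi\in G^{2a}$ if and only if $\xi+h/\sqrt\varepsilon\in G^0$. The Cameron–Martin formula and Hölder's inequality with exponent $L^2$ give

$$\mathbb P(G^0)\le\mathbb P(G^{2a})\le\mathbb P(G^0)^{1-L^{-2}}\exp\Big(\frac{L^2\|h\|^2}{2\varepsilon}\Big).$$

By (i), $\mathbb P(G^0)^{-L^{-2}}\to1$. The exponential tends to $1$ because $a$ is smaller than every power of $\varepsilon$. ∎

## 3 The KJMA law and metastability

Put $n=L^{5(d+2)}$, and tile $\{t\ge0\}$ by the *blocks* $ni+[0,n)^{1+d}$, where $i\in\mathbb Z_+\times\mathbb Z^d$. The *core* of a block consists of its lattice points at distance at least $2L^4$ from its boundary. A block is *marked* if $E_j^0$ occurs for some $j$ in its core. Blocks are marked independently, with a common probability $\pi_\varepsilon$. Define

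$$\kappa_\varepsilon=\pi_\varepsilon\,n^{-(d+1)},\qquad\ell=\ell_\varepsilon=\kappa_\varepsilon^{-1/(d+1)}.$$

Let $\Pi$ be a Poisson process of unit intensity on $[0,\infty)\times\mathbb R^d$. The Johnson–Mehl set is

$$\mathcal J=\bigcup_{(s,y)\in\Pi}\big\{(t,x):|x-y|\le c(t-s)\big\}.$$

**Theorem 3.1.** *Assume $(\mathbf A_1)$ and $(\mathbf A_2)$, and let $u^\varepsilon$ solve (1.2). Then*

$$\lim_{\varepsilon\to0}\varepsilon\log\kappa_\varepsilon=-V,\qquad\lim_{\varepsilon\to0}\varepsilon\log\ell_\varepsilon=\frac V{d+1}.$$

*The finite-dimensional distributions of $\big(u^\varepsilon(\ell_\varepsilon t,\ell_\varepsilon x)\big)_{t>0,\,x\in\mathbb R^d}$ converge to those of $\mathbf 1_{\mathcal J}$.*

The two limits follow from Theorem 2.1(i). In particular, $\ell$ exceeds every power of $L$. The convergence needs three lemmas.

**Lemma 3.1.** *The centers of the marked blocks, divided by $\ell$, converge in law to $\Pi$. Moreover, let $K$ be bounded. With probability tending to $1$, every block which has its center in $\ell K$ and contains a point $j$ at which $E_j^{2a}$ occurs is marked.*

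**Proof.** A rescaled block has volume $(n/\ell)^{d+1}=\pi_\varepsilon\to0$. This gives the Poisson limit, and shows that $O(1/\pi_\varepsilon)$ blocks have their center in $\ell K$. It remains to show that one block violates the second claim with probability $o(\pi_\varepsilon)$.

Let $q=\mathbb P(E_0^0)$. A core contains at least $(n/8L^4)^{d+1}$ points at which the events $E_j^0$ are independent. Since $q$ is exponentially small, $\pi_\varepsilon\ge\frac12(n/8L^4)^{d+1}q$. A block has at most $CL^4n^d$ lattice points outside its core. By Theorem 2.1(ii), the probability that $E_j^{2a}$ occurs at one of them is at most

$$CL^4n^dq\le CL^{4(d+2)}n^{-1}\pi_\varepsilon=o(\pi_\varepsilon).$$

By Theorem 2.1(ii) again, the probability that some $E_j^{2a}$ occurs in the core of an unmarked block is $o(\pi_\varepsilon)$. ∎

Fix $V'\in(\frac d{d+1}V,V)$. Let $\Omega_\varepsilon$ be the event that $Q_{L^{10}}(p)$ is $M$-regular for all $|p|\le\ell L^4$, and is $V'$-regular when, in addition, $p$ has time $0$. Apply Lemma 2.1 to the cylinders $Q_{2L^{10}}(j)$ with lattice centers. Since $\ell^{d+1}=e^{(V+o(1))/\varepsilon}$, a union bound gives $\mathbb P(\Omega_\varepsilon)\to1$.

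Fix $\eta\in(0,c/8]$, and let $T,R,\delta$ be given by Lemma 2.4, with $\delta\le\delta_1$. We use the following terms.

- A *defect* is a point where $|\omega^\varepsilon|>\delta$.
- A point $p$ is *calm* if $Q_{L^2}(p)$ contains no defect.
- A point $p$ with $t\ge0$ is *live* if it is calm and $u^\varepsilon(p)>2\beta$.

On $\Omega_\varepsilon$, the defects in each of the above cylinders are covered by $N=N(M,\delta)$ balls of radius $4$. By Lemma 2.2, $|u^\varepsilon|\le A_*$ in these cylinders, at distance at least $1$ from their boundaries. The next two lemmas are deterministic statements on $\Omega_\varepsilon$, for small $\varepsilon$.

**Lemma 3.2.** *Let $(s,y)$ and $p=(t,x)$ have norm at most $\ell L^4$, with $s\ge1$. Suppose $u^\varepsilon$ has a droplet of radius $L$ at $(s,y)$. If $p$ is calm, $t-s\ge L^3$ and $|x-y|\le(c-2\eta)(t-s)$, then $u^\varepsilon$ has a droplet of radius $L$ at $p$.*

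**Proof.** The $N$ balls destroy calmness during a total time $O(L^2)$. So the segment from $(s,y)$ to $p$ contains a calm point in every time interval of length $L^3$. By induction, we may assume $t-s\le3L^3$.

Let $v=(x-y)/(t-s)$ and $R_1=2R+6cT$. Choose $y_0,\dots,y_N\in B_{L/2}$ at mutual distances larger than $2R_1+8(1+c)$. Consider the parallel tubes

$$\big\{(t',x'):\ s\le t'\le t,\ |x'-y-y_i-v(t'-s)|\le R_1\big\},\qquad0\le i\le N.$$

A ball of radius $4$ meets at most one of them, so some tube contains no defect. Apply Lemma 2.4(i) with $R'=R$ on consecutive time intervals of lengths in $[T,2T]$. This carries a droplet of radius $R$ along the axis of that tube, up to time $t-2L/\eta$.

Since $p$ is calm, Lemma 2.4(i) also applies on the remaining interval. The radius becomes $R+2(c-\eta)L/\eta$. The center is within $L/2+2(c-2\eta)L/\eta$ of $x$. Hence the droplet contains $B_L(x)$. ∎

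**Lemma 3.3.** *Fix $K>0$. If $p=(t,x)$ is live and $|p|\le K\ell$, then $E_j^{2a}$ occurs at some $j$ with $0\le t_j\le t+1$ and*

$$|x-x_j|\le(c+3\eta)(t-t_j)+L^7 .$$

**Proof.** In Steps 1 to 3, $p=(t,x)$ denotes an arbitrary live point with $|p|\le\ell L^4$.

*Step 1: $t>2L^3$.* Suppose $t\le2L^3$. The cylinder $Q_{L^{10}}(0,x)$ is $V'$-regular. Extend $\omega^\varepsilon$ from it as in the proof of Theorem 2.1(i), and let $\bar u$ be as in Lemma 2.6 with $\alpha=a$. Lemma 2.3(c) on $[0,t]\times B_{L^4}(x)$ gives $u^\varepsilon(p)\le\bar u(p)$. Since $p$ is calm, Lemma 2.6 gives $\bar u(p)\le2\beta$. This is a contradiction.

*Step 2: short steps.* Suppose $Q_{2L^2}(p)$ contains no defect. By Lemma 2.4(ii), there is $x'$ with $|x'-x|\le(c+2\eta)L$ and $u^\varepsilon(t-L,x')>2\beta$. The point $(t-L,x')$ is calm, and hence live.

*Step 3: long steps.* Let $j$ be a lattice point nearest to $p$. We claim that either there is a live point in $[t-L^3,t-L]\times B_{2L^4}(x)$, or $E_j^{2a}$ occurs.

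Suppose there is no such live point. Avoiding the times of the $N$ balls, choose $s\in[t-L^3/2,\,t-2L]$ such that all points of $[s,s+L]\times B_{2L^4}(x)$ are calm. Then $u^\varepsilon\le2\beta$ on this set. By Lemma 2.3(b),

$$u^\varepsilon-w_j^a\le Ce^{-\lambda L}\le\frac a{2\Lambda}\quad\text{on }\{s+L\}\times B_{L^4/2}(x_j).$$

Lemma 2.3(c) then gives

$$u^\varepsilon(p)-w_j^a(p)\le-\frac a{2\Lambda}+Ce^{CL^3-L^4/2}<0 .$$

Thus $w_j^a(p)>\beta$. Apply Proposition 2.1 with $r=L$ and $\alpha_0=b=a$. It shows that $w_j^{2a}$ has a droplet of radius $R_0$ at a point of $Q^-_{L/2}(p)$. Since $p$ is calm, Lemma 2.4(i) enlarges this droplet to radius $L$ inside $Q_{L^2}(p)\subset D_j$. So $E_j^{2a}$ occurs.

*Step 4: the chain.* Start from the point in the statement. Take a short step whenever Step 2 applies, and otherwise use Step 3. Each step lowers the time by at least $L$ and moves at most $2L^4$ in space, so the chain stays in $\{|p|\le\ell L^4\}$. By Step 1, it must stop at a point $p_*=(t_*,x_*)$ where the second alternative of Step 3 holds.

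Consider the points of the chain in a time interval of length $L^6$. They lie within distance $CL^9$ of each other, so only $N$ balls of defects are relevant to them. A long step starts within time $2L^2+4$ of the center of one of these balls. Since the times are $L$-separated, at most $5NL$ long steps start in the interval. Together they move at most $10NL^5\le\eta L^6$. Therefore

$$|x-x_*|\le(c+3\eta)(t-t_*)+L^6,$$

which proves the lemma. ∎

**Proof of Theorem 3.1.** Fix $(t,x)$ with $t>0$, and consider the backward cones

$$\Gamma=\{(s,y):s\ge0,\ |x-y|\le c(t-s)\},$$

$$\Gamma^\pm=\{(s,y):s\ge0,\ |x-y|\le(c\pm4\eta)(t-s)\pm\eta\}.$$

We work on the intersection of three events: $\Omega_\varepsilon$, the event of Lemma 3.1 for $K=\Gamma^+$, and the event that $|\omega^\varepsilon|\le\varepsilon^{1/4}$ on $Q_{2L^2}(\ell t,\ell x)$. Its probability tends to $1$. On it, every point of

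$$\Sigma=\{\ell t-\sqrt L\}\times B_L(\ell x)$$

is calm.

*Case 1: some marked block has its center in $\ell\Gamma^-$.* Then $E_j^0$ occurs at a point $j$ of its core. Since $u^\varepsilon\ge-A_*$ on $D_j$, comparison gives $u^\varepsilon\ge w_j^0$. So $u^\varepsilon$ has a droplet of radius $L$ in that block. Since $n=o(\ell)$, Lemma 3.2 applies and gives $u^\varepsilon\ge1-\beta$ on $\Sigma$. Lemma 2.3(d), used with $\delta=\varepsilon^{1/4}$ over the time $\sqrt L$, yields

$$\sup_{B_{L/2}(\ell x)}|u^\varepsilon(\ell t,\cdot)-1|=o(1).\tag{3.1}$$

*Case 2: no marked block has its center in $\ell\Gamma^+$.* Suppose a point of $\Sigma$ were live. Lemma 3.3 would give a point $j$ at which $E_j^{2a}$ occurs, in a block with center in $\ell\Gamma^+$. By Lemma 3.1 that block would be marked. Hence $u^\varepsilon\le2\beta$ on $\Sigma$, and Lemma 2.3(d) gives $u^\varepsilon(\ell t,\ell x)=o(1)$.

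Let $Y^\varepsilon(t,x)$ be the indicator that some marked block has its center in $\ell\Gamma$. The upper limit of the probability that neither case occurs is at most $|\Gamma^+\setminus\Gamma^-|=O(\eta)$. Since $\eta$ is arbitrary and $Y^\varepsilon$ does not depend on it,

$$u^\varepsilon(\ell t,\ell x)-Y^\varepsilon(t,x)\to0\quad\text{in probability}.$$

By Lemma 3.1, the finite-dimensional distributions of $Y^\varepsilon$ converge to those of $\mathbf 1_{\mathcal J}$. ∎

**Remark 3.1.** Theorem 3.1 characterizes $\kappa_\varepsilon$ up to a factor $1+o(1)$, whatever the auxiliary choices in its definition. We have computed only its exponential order, and not its prefactor. The proof uses the comparison principle and the additive form of the noise, so it does not cover general systems or multiplicative noise.

## 4 Applications

### 4.1 The Avrami formula and limiting measures

**Proposition 4.1.** *Assume $(\mathbf A_1)$ and $(\mathbf A_2)$, and put $\Phi(t)=1-\exp\big(-\frac{|B_1|c^d}{d+1}t^{d+1}\big)$.*

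*(i) For every $t>0$ and $x\in\mathbb R^d$, the solution of (1.2) satisfies*

$$\lim_{\varepsilon\to0}\mathbb P\big(u^\varepsilon(\ell_\varepsilon t,x)>\tfrac12\big)=\Phi(t).$$

*(ii) Replace the initial datum by arbitrary continuous data, possibly random and dependent on $\varepsilon$. Then for all $t,r,\gamma>0$,*

$$\liminf_{\varepsilon\to0}\mathbb P\Big(\sup_{B_r}|u^\varepsilon(\ell_\varepsilon t,\cdot)-1|\le\gamma\Big)\ge\Phi(t).$$

*(iii) Every family $\mu^\varepsilon$ of invariant measures on $C(\mathbb R^d)$ converges weakly, as $\varepsilon\to0$, to the Dirac mass at the constant function $1$.*

**Proof.** We have $\mathbb P((t,0)\notin\mathcal J)=e^{-|\Gamma|}$ and $|\Gamma|=|B_1|c^dt^{d+1}/(d+1)$. This gives (i) for $x=0$. The proof of Theorem 3.1 is unchanged if the point $\ell x$ is replaced by a fixed $x$.

Lemma 3.2 and Case 1 use $u^\varepsilon$ only at times $t\ge1$, where Lemma 2.2 holds for all initial data. So (3.1) gives (ii) after letting $\eta\to0$. For (iii), apply (ii) to stationary solutions and let $t\to\infty$. ∎

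Part (i) is formula (1.3) with $\kappa=\kappa_\varepsilon$. Together, (i) and (ii) show that the metastable phase is asymptotically the slowest initial state.

### 4.2 Space-time white noise on the line

Let $F(s)=-\int_0^sf$, and let $\theta_*$ be the zero of $F$ in $(\theta,1)$.

**Proposition 4.2.** *If $d=1$ and $\rho$ is the Dirac mass, then*

$$V=4\int_0^{\theta_*}\sqrt{2F(s)}\,ds .$$

**Proof.** Let $H(u)=\int\big(\frac12u_x^2+F(u)\big)dx$. Let $\varphi$ be the even positive stationary solution that vanishes at infinity. It satisfies $\frac12\varphi_x^2=F(\varphi)$ and $\varphi(0)=\theta_*$. Hence $H(\varphi)=2\int_0^{\theta_*}\sqrt{2F}$, and we must show that $V=2H(\varphi)$.

*Lower bound.* With $G=u^h_{xx}+f(u^h)$,

$$\frac d{dt}H(u^h)=-\|G\|^2_{L^2(\mathbb R)}-\langle G,h\rangle\le\tfrac14\|h(t)\|^2_{L^2(\mathbb R)}.$$

If $u^h\to1$, there is a first time at which $\max u^h=\theta_*$. At that time $F(u^h)\ge0$, so

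$$H(u^h)\ge\int|u^h_x|\sqrt{2F(u^h)}\,dx\ge H(\varphi).$$

Thus $\frac12\|h\|^2\ge2H(\varphi)$.

*Upper bound.* For $s>0$, let $w_\pm$ solve (1.1) with data $\varphi_\pm(x)=\varphi(|x|\mp s)$. These data are the maximum and the minimum of two translates of $\varphi$. Hence $w_+$ increases and $w_-$ decreases, each to a stationary solution.

The stationary solutions with values in $[0,1]$ are $0$, $\theta$, $1$, the translates of $\varphi$, and periodic solutions with maximum below $\theta_*$. It follows that $w_+\to1$ locally uniformly and $w_-\to0$ in $L^2$.

Now concatenate four paths.

1. The path $t\,w_-(S+t)$, for $0\le t\le1$. Its cost tends to $0$ as $S\to\infty$.
2. The time reversal of $w_-$, from $w_-(S+1)$ to $\varphi_-$. Its cost is $2H(\varphi_-)-2H(w_-(S+1))\le2H(\varphi)$.
3. The path $(1-t)w_-(t)+t\,w_+(t)$, for $0\le t\le1$. Its cost is at most $C\|\varphi_+-\varphi_-\|^2_{L^2(\mathbb R)}$.
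4. The free solution $w_+$, from time $1$ on.

Letting $S\to\infty$ and then $s\to0$ gives $V\le2H(\varphi)$. ∎

**Example 4.1.** Consider the stochastic Nagumo equation on the line,

$$\partial_tu=\partial_x^2u+u(1-u)(u-\theta)+\sqrt\varepsilon\,\xi,\qquad0<\theta<\tfrac12 .$$

Up to an affine change of variables, this is the Allen–Cahn equation with an external field. Here $c=(1-2\theta)/\sqrt2$, and

$$\lim_{\varepsilon\to0}\mathbb P\big(u^\varepsilon(\ell_\varepsilon t,0)>\tfrac12\big)=1-e^{-ct^2},\qquad\lim_{\varepsilon\to0}\varepsilon\log\ell_\varepsilon=2\int_0^{\theta_*}s\sqrt{\theta-\tfrac23(1+\theta)s+\tfrac12s^2}\;ds .$$

The relaxation exponent is half the cost of one critical droplet. The limiting profile is $1-e^{-ct^2}$, in place of the exponential law found on a bounded interval.
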